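\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\def\step#1#2{\par\medskip\noindent{\underline{\it Step~#1.}}\emph{ #2}\par\noindent}
\def\eps{\varepsilon}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathcal{C}}
\def\G{\mathcal{G}}
\def\U{\mathcal{U}}
\def\H{\mathcal{H}}
\def\PE{P_{\rm Eucl}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{thmmain}{Theorem}
\renewcommand{\thethmmain}{\Alph{thmmain}}

\title[The $\eps-\eps^\beta$ property in a percolation cluster]{The $\eps-\eps^\beta$ property in a percolation cluster, and the shape of isoperimetric sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We establish an $\eps-\eps^\beta$ property in the infinite cluster of supercritical bond percolation on $\Z^d$, $d\geq 3$. We deduce that isoperimetric sets have no long filaments, and that Cheeger optimisers converge to the Wulff crystal in the Hausdorff distance, at an algebraic rate. The same estimates prove Benjamini's conjecture on the Cheeger constant of the giant component of a box, again with a rate.
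\end{abstract}

\maketitle

\section{Introduction}

Let $d\geq 3$ and $p>p_c(\Z^d)$. Each edge $e$ of $\Z^d$ is independently open, $\omega(e)=1$, with probability $p$, and otherwise closed, $\omega(e)=0$. We denote by $\C$ the infinite open cluster and by $\theta$ its density, and we set $Q_n=[-n,n]^d$, $\Lambda_n=Q_n\cap\Z^d$ and $\C_n=\C\cap\Lambda_n$. The volume and the perimeter of $E\subseteq\Z^d$ are
\begin{align*}
|E|:=\# E\,, && P(E):=\sum_{e\in\partial E}\omega(e)\,,
\end{align*}
where $\partial E$ consists of the edges with exactly one endpoint in $E$. In $P(E;S)$ we only count the edges with both endpoints in $S$. A set $E\subseteq\C_n$ is \emph{isoperimetric} if it has least perimeter among the subsets of $\C_n$ of the same volume.

Isoperimetry in $\C$ was first studied because of its role for the random walk, and bounds of the correct order are proved in~\cite{BM,MR,Pe}. Let $\G_n$ be the largest component of the open subgraph of $\Lambda_n$, and consider the Cheeger constants
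\[
\Phi_n:=\min_{\substack{H\subseteq \G_n\\ 0<|H|\leq |\G_n|/2}}\frac{P(H;\Lambda_n)}{|H|}\,,\qquad\qquad
\widehat\Phi_n:=\min_{\substack{H\subseteq \C_n\\ 0<|H|\leq |\C_n|/d!}}\frac{P(H)}{|H|}\,.
\]
The minimisers for $\widehat\Phi_n$ are isoperimetric sets, called \emph{Cheeger optimisers}. Benjamini conjectured that $n\Phi_n$ has a limit. In the plane, Biskup, Louidor, Procaccia and Rosenthal~\cite{BLPR} proved this for the modified constant, and showed that the rescaled optimisers approach a Wulff crystal in the Hausdorff distance. Gold~\cite{G2} then settled the original conjecture in the plane. For $d\geq 3$, Gold~\cite{G1} proved that $n\widehat\Phi_n$ converges and that the optimisers approach a Wulff crystal in $L^1$, and Dembin~\cite{De} treated sets anchored at the origin. These results, like the related law of large numbers for minimal cuts~\cite{CT}, come with no rate. Fluctuations about the mean are estimated in~\cite{BR,PR,RT}.

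The uniform shape theorem for $d\geq 3$ is left open in~\cite{G1}, where the obstacle is identified as the possible presence of long thin filaments. Such filaments carry a negligible part of both volume and perimeter, and the same difficulty is familiar from the theory of phase coexistence~\cite{BIV}. In this paper we solve the problem, with a rate, and for isoperimetric sets of all volumes from a power of $\log n$ up to $|\C_n|/d!$.

We take the strategy from the isoperimetric problem with density. Cutting off a filament of volume $\eps$ saves a perimeter of order $\eps^\kappa$, where throughout the paper
\[
\kappa:=\frac{d-1}d\,.
\]
Hence the filament cannot exist if the volume $\eps$ can be restored elsewhere at a much lower price. Almgren~\cite{Al} restores it by a smooth deformation. Cinti and Pratelli~\cite{CP}, and Pratelli and Saracco~\cite{PS} for two unrelated and anisotropic densities, showed that much rougher media can be handled. They displace the boundary over a window far wider than $\eps^{1/d}$, and they choose the width so as to balance the geometric cost against the cost of moving a surface through the medium. The outcome is their $\eps-\eps^\beta$ property. We use the following lattice version.

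\begin{defin}[The $\eps-\eps^\beta$ property]
A set $E\subseteq\C_n$ has the $\eps-\eps^\beta$ property up to $\bar\eps$, with error $L$, if for every integer $\eps$ with $|\eps|\leq\bar\eps$ there is $F\subseteq\C_n$ such that
\begin{align*}
|F|=|E|+\eps\,, && P(F)\leq P(E)+|\eps|^\beta+L\,.
\end{align*}
\end{defin}

In lattice units $|\eps|$ is large, so the useful exponents are $\beta<\kappa$. The argument of~\cite{PS} needs the perimeter density to be continuous in space. Here both densities are discontinuous and may vanish, and stationarity together with concentration of measure will take the place of continuity.

We say that a statement holds \emph{eventually} if, almost surely, it holds for all large $n$. The positive constants $c,\,C$ may change from line to line. They depend only on $d$ and $p$, and on $\gamma$ and $M$ when these appear.

\begin{thmmain}[The $\eps-\eps^\beta$ property]\label{thmA}
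Given $\gamma\in(0,1)$ and $M>0$, there are $\beta=\beta(d,\gamma)<\kappa$ and $C$ such that, eventually, every $E\subseteq\C_n$ with $|E|\leq\frac34|\C_n|$ and $P(E)\leq M|E|^\kappa$ has the $\eps-\eps^\beta$ property up to $|E|^{1-\gamma}$, with error $(\log n)^C$.
\end{thmmain}

No minimality is assumed here. For minimisers we obtain the following bound, both for the set and for its complement.

\begin{thmmain}[Absence of filaments]\label{thmB}
Given $\gamma\in(0,1)$, there is $C$ such that the following holds eventually. Let $E\subseteq\C_n$ be isoperimetric, with $|E|\leq|\C_n|/2$. Let either $Y=E$ and $S\subseteq\Z^d$, or $Y=\C\setminus E$ and $S\subseteq\Lambda_n$. If $|Y\cap S|\leq |E|^{1-\gamma}$, then at most $(\log n)^C$ points of $Y$ have distance larger than $C|Y\cap S|^{1/d}$ from $\Z^d\setminus S$.
\end{thmmain}

A few exceptional points are to be expected. Indeed, a dangling end of $\C$ has perimeter $1$, wherever it lies, so it is a cheap way of reaching an exact volume.

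In Section~\ref{sec2} we construct a norm $\tau$ on $\R^d$, depending only on $d$ and $p$. We write $P_\tau(X;\Omega)=\int_{\Omega\cap\partial^*X}\tau(\nu_X)\,d\H^{d-1}$, omitting $\Omega$ when it is $\R^d$, and
\begin{align*}
W:=\{y\in\R^d:\ y\cdot\nu\leq\tau(\nu)\ \ \forall\,\nu\}\,, && \lambda:=d\,|W|^{1/d}\theta^{-\kappa}\,.
\end{align*}

\begin{thmmain}[Uniform shape theorem]\label{thmC}
There are $c,\,C$ such that the following holds eventually. Let $E\subseteq\C_n$ be isoperimetric, with $(\log n)^C\leq|E|\leq|\C_n|/d!$, and define $\rho$ by $\theta|\rho W|=|E|$. Then $\big|P(E)-\lambda|E|^\kappa\big|\leq|E|^{\kappa-c}$, and for some $x\in\R^d$ the inclusions
\begin{equation}\label{incl}
\C\cap\big(x+(\rho-\rho^{1-c})W\big)\ \subseteq\ E\ \subseteq\ x+(\rho+\rho^{1-c})W
\end{equation}
hold up to at most $(\log n)^C$ points. Moreover, every Cheeger optimiser has Hausdorff distance at most $n^{1-c}$ from a translate of the dilate of $W$ of volume $(2n)^d/d!$.
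\end{thmmain}

By the last assertion, $W$ is a dilate of the crystal of~\cite{G1}. The factor $1/d!$ ensures that the crystal fits in the box. For Cheeger optimisers alone, outer filaments could be removed without restoring the volume, since subsets are admissible competitors. This is no longer so for inner filaments, nor for either kind when the volume is prescribed. Our last result is a by-product of the proof of Theorem~\ref{thmA}.

\begin{thmmain}[Benjamini's conjecture]\label{thmD}
Let $h$ be the minimum of $P_\tau(X;(-1,1)^d)/|X|$ among the sets $X\subseteq(-1,1)^d$ with $0<|X|\leq2^{d-1}$. There is $c$ such that, eventually, $|n\Phi_n-h/\theta|\leq n^{-c}$.
\end{thmmain}

To our knowledge, for $d\geq3$ the convergence of $n\Phi_n$ had not been proved, and no rate was known for $n\widehat\Phi_n$ or for the shape, even in $L^1$. We do not try to optimise the exponents.

Section~\ref{sketch} outlines the proof of Theorem~\ref{thmA}, and Section~\ref{prel} collects the known results that we need. Theorem~\ref{thmA} is proved in Section~\ref{sec2}, and the other three theorems in Section~\ref{sec3}.

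\subsection{An outline of the proof of Theorem~\ref{thmA}}\label{sketch}

Suppose that, for some $\alpha>0$, the sets of volume about $\rho^d$ satisfy the sharp isoperimetric inequality up to an error $\rho^{d-1-\alpha}$. Suppose also that each translate of $\rho W$ contains a ``droplet'' $D$ which almost fills it and is optimal up to the same error. Take $\rho\gg\eps^{1/d}$, and slide $\rho W$ from the inside of $E$ towards the outside until a volume $\eps$ sticks out. Then
\[
P(E\cup D)-P(E)\leq P(D)-P(D\cap E)\leq C\,\frac\eps\rho+C\rho^{d-1-\alpha}\,.
\]
This way of comparing a set with its union with a ball is classical, see~\cite{GMT}. As in~\cite{PS}, the first term is geometric and the second one is due to the medium. They balance for $\rho=\eps^{1/(d-\alpha)}$, giving the exponent $1-\frac1{d-\alpha}<\kappa$. The parameter $\gamma$ appears because $\rho$ must also stay well below the size of $E$.

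The main work is to obtain a positive $\alpha$. In a window of size $\ell$, a set of controlled perimeter is close to one of a small number of coarse shapes. By concentration, the least cost of realising a given shape is nearly the same in all windows. In this sense a piece of boundary can be translated almost for free. From these costs we build a deterministic norm $\tau_\ell$, and we show that at larger scales it describes the perimeter \emph{both from below and from above}, with an algebraic error. This forces $\tau_\ell$ and $\tau_{2\ell}$ to be algebraically close, which gives the rate.

\subsection{Some properties of perimeters and of percolation clusters}\label{prel}

Distances are taken in the sup norm, and $\Lambda_r(z)=z+\Lambda_r$. When a lattice set is compared with a subset of $\R^d$, we identify it with the union of the unit cubes centred at its points. Thus $|\cdot|$ is also the Lebesgue measure, and $|\partial A|$ is the Euclidean perimeter $\PE(A)$. Inside a convex set of diameter $r\geq 1$, counting points or measuring their cubes makes a difference $O(r^{d-1})$. In an open cube $B$ of side $s$, the relative isoperimetric inequality gives
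\begin{align}\label{relis}
\mu^\kappa\leq C\PE(X;B)\,, && \mu\leq Cs\,\PE(X;B)\,, && \text{where }\mu=\min\{|B\cap X|,|B\setminus X|\}\,.
\end{align}
Besides the coarea formula, we use three well-known theorems.

\begin{thm}[Quantitative Wulff inequality, \cite{FMP}]\label{wulff}
For every norm $\tau$ one has $P_\tau(W)=d|W|$, and every set $X$ of finite perimeter with $|X|=|rW|>0$ satisfies
\[
P_\tau(X)\geq d\,|W|^{1/d}|X|^\kappa\bigg(1+c(d)\min_{x\in\R^d}\frac{|X\Delta(x+rW)|^2}{|X|^2}\bigg)\,.
\]
\end{thm}

\begin{thm}[Bounded differences, \cite{McD}]\label{mcd}
If a function of $N$ independent variables changes by at most $D$ when one of them is changed, then it deviates from its mean by more than $t$ with probability at most $2\exp(-2t^2/(ND^2))$.
\end{thm}

Call the cube $\Lambda_{5K}(x)$ \emph{good} if its open subgraph has exactly one component of diameter at least $K$, and this \emph{large component} meets every cube $\Lambda_K(y)\subseteq\Lambda_{5K}(x)$. The next result rests on~\cite{GM}; see~\cite{AP,Pi} and~\cite[Chapters~7 and~8]{Gr}.

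\begin{thm}[Supercritical percolation]\label{perc}
The probability that $\Lambda_{5K}$ is not good is at most $Ce^{-cK}$. So is the probability that the cluster of the origin is finite and has diameter at least $K$.
\end{thm}

From now on $K=\lceil(\log n)^2\rceil$. By the Borel--Cantelli lemma, eventually all the cubes $\Lambda_{5K}(x)$ with $x\in\Lambda_{4n}$ are good, and all finite clusters meeting $\Lambda_{5n}$ have diameter less than $K$. We draw two consequences.

The first one is a way of filling the subsets of $\C$, similar to the coarsening in~\cite{AD}. Let $\pi:\Z^d\to\C$ be the identity on $\C$, and let it send each finite cluster to one point of $\C$ closest to that cluster. Then $\pi$ moves the points of $\Lambda_{3n}$ by at most $2K$. For $A\subseteq\C_{2n}$ we set
\[
\hat A:=\{x\in\Lambda_{3n}:\ \pi(x)\in A\}\,.
\]
Clearly $\hat A\cap\C=A$, and $\partial\hat A$ and $\partial A$ contain the same open edges. If $xy\in\partial\hat A$, then $\pi(x)$ and $\pi(y)$ both lie in the large component of $\Lambda_{5K}(x)$, and exactly one of them is in $A$. So this cube contains an open edge of $\partial A$. Consequently, for all $z$ and $r$,
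\begin{align}\label{fill}
\#\{e\in\partial\hat A:\ e\subseteq\Lambda_r(z)\}\leq CK^dP(A;\Lambda_{r+5K}(z))\,, && |\partial\hat A|\leq CK^dP(A)\,.
\end{align}

The second one concerns volumes. Let $B\subseteq\Lambda_{4n}$ be a lattice cube of side $b\geq K^{2d+1}$. Eventually, $|\C\cap B|$ equals the number of points of $B$ which are joined by an open path to distance $K$. This number has mean $(\theta+O(e^{-cK}))|B|$, depends on $Cb^d$ edges, and changes by at most $CK^d$ with each of them. By Theorem~\ref{mcd} it deviates from its mean by more than $b^{d-1}/2$ with probability at most $2e^{-cK}$. Hence, eventually, all these cubes satisfy
\begin{equation}\label{volcube}
\big||\C\cap B|-\theta|B|\big|\leq b^{d-1}\,.
\end{equation}
Given $X\subseteq Q_{3n}$, replace it by the union of the cubes of a grid of side $b$ of which it fills more than half. By~\eqref{relis} and~\eqref{volcube}, for $K^{2d+1}\leq b\leq n/2$ we get
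\begin{equation}\label{vol}
\big||\C\cap X|-\theta|X|\big|\leq C\big(|X|/b+b\,\PE(X)\big)\,.
\end{equation}

\section{Proof of the $\eps-\eps^\beta$ property}\label{sec2}

We first compare the perimeter in $\C$ with a deterministic one, and then we construct the competitor. Both proofs are divided into steps. We set
\begin{align*}
a:=\frac1{16d}\,, && \ell_n:=K^{32d^2}\,,
\end{align*}
so that $K^{2d}\leq\ell^a$ whenever $\ell\geq\ell_n$.

\begin{prop}\label{hom}
There is a norm $\tau$, invariant under permutations and reflections of the coordinates, such that the following holds eventually. Let $\ell$ be an integer with $\ell_n\leq\ell\leq n^{1/4}$, let $\Omega\subseteq\R^d$ be open, and let $\Omega'$ be its open $\ell^3$-neighbourhood.
\begin{enumerate}
\item[(i)] For every $A\subseteq\C_{2n}$ there is a set $X\subseteq Q_{3n}$ of finite perimeter such that
\begin{align*}
P_\tau(X;\Omega)\leq P(A;\Omega')+C\ell^{-a}P(A)\,, && |X\Delta\hat A|\leq C\ell^4P(A)\,.
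\end{align*}
\item[(ii)] For every set $X\subseteq Q_{3n/2}$ of finite perimeter there is $A\subseteq\C_{2n}$, contained in the $\ell^3$-neighbourhood of $X$, such that
\begin{align*}
P(A;\Omega)\leq P_\tau(X;\Omega')+C\ell^{-a}P_\tau(X)\,, && |X\Delta\hat A|\leq C\ell^4P_\tau(X)\,.
\end{align*}
\end{enumerate}
\end{prop}

\begin{proof}
We prove both claims for a norm $\tau_\ell$ depending on the scale, and in the last step we pass to the limit.

\step{I}{The cost of a coarse shape, and the norm $\tau_\ell$.}
For an edge $e=(x,x+e_i)$ and a function $u$, write $\vec e=e_i$, $\nabla u(e)=u(x+e_i)-u(x)$ and $\bar u(e)=(u(x)+u(x+e_i))/2$. The product rule reads $\nabla(uw)=\bar u\,\nabla w+\bar w\,\nabla u$. Let $\ell$ be a large integer, $\varphi(y)=\max\{0,1-|y|_\infty/\ell\}$, and $\varphi_z=\varphi(\cdot-z)$. For $z\in\Z^d$ and $A\subseteq\Z^d$ we define
\begin{align*}
P_z(A)&:=\sum_e\omega(e)\,\bar\varphi_z(e)\,|\nabla\chi_A(e)|\,,\\
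\xi_z(A)&:=\sum_e\bar\varphi_z(e)\nabla\chi_A(e)\,\vec e=-\sum_e\bar\chi_A(e)\nabla\varphi_z(e)\,\vec e\ \in\R^d\,.
\end{align*}
Only the edges inside $\Lambda_\ell(z)$ contribute. For any two sets,
\begin{equation}\label{lip}
|\xi_z(A)-\xi_z(A')|\leq\sum_e|\bar\chi_A(e)-\bar\chi_{A'}(e)|\,|\nabla\varphi_z(e)|\leq\frac d\ell\,\big|(A\Delta A')\cap\Lambda_\ell(z)\big|\,.
\end{equation}
Let $b=\lfloor\ell^{1-4a}\rfloor$, and call \emph{blocks} the cubes $\Lambda_b(y)$ with $y\in(2b+1)\Z^d$. Let $\U$ be the family of the intersections of $\Lambda_\ell$ with unions of blocks, so that $\#\U\leq\exp(C\ell^{1/4})$. For $U\in\U$ we set
\begin{align*}
G_z(U):=\min_{A\subseteq\Lambda_\ell(z)}\Big\{P_z(A)+\frac d\ell\,|A\Delta(U+z)|\Big\}\,, && g(U):=\mathbb E\,G_0(U)+\ell^{d-5/4}\,.
\end{align*}
The law of $G_z(U)$ does not depend on $z$. This variable depends on $C\ell^d$ edges and changes by at most $1$ with each of them. Since $d\geq3$, by Theorem~\ref{mcd} it deviates from its mean by more than $\ell^{d-5/4}$ with probability at most $2\exp(-c\ell^{1/2})$. A union bound and the Borel--Cantelli lemma show that, eventually,
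\begin{equation}\label{conc}
g(U)-2\ell^{d-5/4}\leq G_z(U)\leq g(U)\qquad\text{for all }\ell_n\leq\ell\leq n,\ z\in\Lambda_{3n},\ U\in\U\,.
\end{equation}
This is the last probabilistic estimate of the paper. We now define the deterministic function
\[
\tau_\ell(\nu):=\min\Big\{\sum_{U\in\U}t_U\,g(U):\ t_U\geq0,\ \sum_{U\in\U}t_U\,\xi_0(U)=\nu\Big\}\,,\qquad\nu\in\R^d\,.
\]
For $U=\{x\in\Lambda_\ell:\pm x_i>b\}$ one has $\xi_0(U)=\pm\sigma e_i$ with $\sigma\geq c\ell^{d-1}$, and $G_0(U)\leq\sigma$. For every $U$ one has $|\xi_0(U)|\leq C\ell^{d-1}$ and $g(U)\geq\ell^{d-5/4}$. Therefore
\begin{equation}\label{taubd}
c\,\ell^{-1/4}|\nu|\leq\tau_\ell(\nu)\leq C|\nu|\,.
\end{equation}
By construction $\tau_\ell$ is convex, positively homogeneous, and invariant under permutations and reflections of the coordinates. So it is a norm, and $\tau_\ell(\xi_0(U))\leq g(U)$ for every $U\in\U$.

\step{II}{Proof of {\rm(i)} for $\tau_\ell$.}
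Let $N_z=P(A;\Lambda_{2\ell}(z))$. We claim that, for every $z\in\Z^d$,
\begin{equation}\label{local}
\tau_\ell(\xi_z(\hat A))\leq P_z(A)+C\ell^{-a}N_z\,.
\end{equation}
If $N_z\leq\ell^{d-9/8}$, we apply~\eqref{lip} with $A'=\emptyset$ or $A'=\Z^d$, for which $\xi_z(A')=0$. With~\eqref{relis} and~\eqref{fill} this gives
\[
|\xi_z(\hat A)|\leq\frac C\ell\,(K^dN_z)^{\frac d{d-1}}\leq CK^{2d}\ell^{-2a}N_z\leq C\ell^{-a}N_z\,,
\]
and~\eqref{local} follows from~\eqref{taubd}. Suppose instead that $N_z>\ell^{d-9/8}$, so in particular $z\in\Lambda_{3n}$. Let $U\in\U$ be formed by the blocks of which $\hat A-z$ fills more than half. By~\eqref{relis} and~\eqref{fill},
\[
\frac1\ell\,\big|(\hat A\Delta(U+z))\cap\Lambda_\ell(z)\big|\leq C\,\frac b\ell\,K^dN_z\leq C\ell^{-a}N_z\,.
\]
We use~\eqref{lip} and~\eqref{conc}, and then we test $G_z(U)$ with $\hat A\cap\Lambda_\ell(z)$. Since $P_z(\hat A)=P_z(A)$, we obtain
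\[
\tau_\ell(\xi_z(\hat A))\leq g(U)+C\ell^{-a}N_z\leq P_z(A)+2\ell^{d-5/4}+C\ell^{-a}N_z\,.
\]
As $\ell^{d-5/4}\leq\ell^{-1/8}N_z$, the claim is proved.

Let now $Z=\int\varphi$ and $f=Z^{-1}\varphi*\chi_{\hat A}$, a Lipschitz function on $\R^d$. The measure $D\chi_{\hat A}$ has density $\nabla\chi_{\hat A}(e)\,\vec e$ on the unit face dual to $e$, and $\varphi$ is $\frac1\ell$-Lipschitz. Hence, for a.e. $y$ in the unit cube centred at $z$,
\[
|Z\,Df(y)-\xi_z(\hat A)|\leq CK^dN_z/\ell\,.
\]
We sum~\eqref{local} over the unit cubes which meet $\Omega$. Since $Z\geq c\ell^d$, $\sum_z\varphi(z)\leq(1+C/\ell)Z$ and $\sum_zN_z\leq C\ell^dP(A)$, we find
\[
\int_\Omega\tau_\ell(Df)\leq P(A;\Omega')+C\ell^{-a}P(A)\,.
\]
Moreover, $\|f-\chi_{\hat A}\|_{L^1}\leq C\ell\,|\partial\hat A|\leq C\ell^2P(A)$. By the coarea formula there is $t\in(1/\ell,1-1/\ell)$ such that $X=\{f>t\}$ has finite perimeter and $(1-2/\ell)P_{\tau_\ell}(X;\Omega)\leq\int_\Omega\tau_\ell(Df)$. Since $|X\Delta\hat A|\leq\ell\|f-\chi_{\hat A}\|_{L^1}$, this set satisfies~(i).

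\step{III}{Proof of {\rm(ii)} for $\tau_\ell$.}
The idea is to superpose the local minimisers of Step~I over all the windows. Let $\psi$ be a standard mollifier, rescaled so as to be supported in $Q_{\ell^2}$. For every finite measure $\mu$ and $1\leq r\leq\ell^2$,
\begin{equation}\label{osc}
\sum_{x\in\Z^d}\ \mathop{\rm osc}_{x+Q_r}(\psi*\mu)\leq Cr\ell^{-2}\,|\mu|(\R^d)\,.
\end{equation}
Choose Borel functions $s_U\geq0$ on the unit sphere with $\sum_Us_U(\nu)\xi_0(U)=-\nu$ and $\sum_Us_U(\nu)g(U)=\tau_\ell(\nu)$, and set
\begin{align*}
f:=\psi*\chi_X\,, && t_U:=\psi*\big(s_U(\nu_X)\,\H^{d-1}|_{\partial^*X}\big)\,, && \Pi:=P_{\tau_\ell}(X)\,.
\end{align*}
Then $Df=\sum_Ut_U\,\xi_0(U)$. From $g(U)\geq\ell^{d-5/4}$ and from~\eqref{taubd} we have
\begin{align}\label{mass}
T:=\sum_U\int t_U\leq\ell^{5/4-d}\,\Pi\,, && \PE(X)\leq C\ell^{1/4}\Pi\,.
\end{align}
Let $A_{z,U}$ be a minimiser for $G_z(U)$, and define on $\Z^d$ the function
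\[
u:=f+\sum_{z\in\Z^d}\sum_{U\in\U}t_U(z)\,\varphi_z\,\chi_{A_{z,U}}\,.
\]
It vanishes outside the $\ell^3$-neighbourhood of $X$. For every edge, $\sum_z\bar\chi_{U+z}(e)\nabla\varphi_z(e)=-\xi_0(U)\cdot\vec e$. So, if $t_U^e$ is the mean of $t_U$ along $e$,
\[
\nabla f(e)=-\sum_{z,U}t_U^e\,\bar\chi_{U+z}(e)\nabla\varphi_z(e)\,.
\]
By the product rule, $\nabla u=I+J$ with
\begin{align*}
I(e)&=\sum_{z,U}t_U(z)\Big[\bar\varphi_z\nabla\chi_{A_{z,U}}+\big(\bar\chi_{A_{z,U}}-\bar\chi_{U+z}\big)\nabla\varphi_z\Big](e)\,,\\
J(e)&=\sum_{z,U}\big(t_U(z)-t_U^e\big)\,\bar\chi_{U+z}(e)\nabla\varphi_z(e)\,.
\end{align*}
By~\eqref{osc} and~\eqref{mass}, $\sum_e|J(e)|\leq C\ell^{d-1}\ell^{-1}T\leq C\ell^{-3/4}\Pi$. By~\eqref{lip}, the modulus of the square bracket, summed over the open edges, is at most $G_z(U)$. In turn $G_z(U)\leq g(U)$ whenever $t_U(z)\neq 0$, by~\eqref{conc}. Thus, summing over the edges with both endpoints in $\Omega$,
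\[
\sum_{e\subseteq\Omega}\omega(e)|I(e)|\leq\sum_{{\rm dist}(z,\Omega)\leq\ell}\ \sum_Ut_U(z)\,g(U)\leq(1+C\ell^{-2})\,P_{\tau_\ell}(X;\Omega')\,,
\]
because $\sum_Ut_U\,g(U)=\psi*(\tau_\ell(\nu_X)\H^{d-1}|_{\partial^*X})$. Altogether,
\begin{equation}\label{tvu}
\sum_{e\subseteq\Omega}\omega(e)|\nabla u(e)|\leq P_{\tau_\ell}(X;\Omega')+C\ell^{-3/4}\Pi\,.
\end{equation}
Next we regard $u\circ\pi$ as a function which is constant on the unit cubes of $\Lambda_{3n}$ and zero elsewhere, and we compare it with $\chi_X$. We have $\sum_x|u(x)-f(x)|\leq C\ell^dT\leq C\ell^{5/4}\Pi$, and $\pi$ is at most $CK^d$-to-one on $\Lambda_{3n}$. The oscillations of $f$ on the cubes $x+Q_{2K}$ add up to at most $CK\PE(X)$. Finally, $\|f-\chi_X\|_{L^1}\leq C\ell^2\PE(X)$. Hence
\[
\|u\circ\pi-\chi_X\|_{L^1}\leq C\ell^3\Pi\,.
\]
The left side of~\eqref{tvu} equals $\int P(\{u>t\};\Omega)\,dt$, and intersecting a set with $\C$ does not increase its perimeter. So, for a suitable $t\in(1/\ell,1-1/\ell)$, the set $A=\C\cap\{u>t\}$ satisfies the first inequality of~(ii). It satisfies the second one because $\hat A=\{u\circ\pi>t\}$.

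\step{IV}{Convergence of the norms.}
Let $k$ be a large integer, $\ell,\ell'\in[k,2k]$ and $n=k^7$. Since the norms are deterministic, to compare them we may use any one configuration for which Steps~II and~III hold with this $n$.

Fix a unit vector $\nu$. Let $X$ be the round cylinder centred at the origin with axis $\nu$, height $2k^5$ and radius $k^6$, and let $\sigma$ be the area of its base. By~\eqref{taubd},
\[
P_{\tau_{\ell'}}(X)\leq2\sigma\tau_{\ell'}(\nu)+C\sigma/k\leq2\sigma\tau_{\ell'}(\nu)(1+Ck^{-3/4})\,.
\]
We apply Step~III at scale $\ell'$ and then Step~II at scale $\ell$, both with $\Omega=\R^d$. This gives a bounded set $X'$ with
\begin{align*}
P_{\tau_\ell}(X')\leq2\sigma\tau_{\ell'}(\nu)(1+Ck^{-a})\,, && |X\Delta X'|\leq Ck^4\sigma\,.
\end{align*}
Pick $y\in\R^d$ with $y\cdot\nu=\tau_\ell(\nu)$ and $|y\cdot\nu'|\leq\tau_\ell(\nu')$ for all $\nu'$. Consider the field $V(w)=\zeta(w\cdot\nu/k^5)\,y$, where $\zeta(t)=\max\{-1,\min\{1,t\}\}$. Its divergence is nonnegative, and equals $\tau_\ell(\nu)/k^5$ in $X$. Therefore
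\[
P_{\tau_\ell}(X')\geq\int_{X'}{\rm div}\,V\geq\frac{\tau_\ell(\nu)}{k^5}\,|X\cap X'|\geq2\sigma\tau_\ell(\nu)(1-C/k)\,.
\]
We conclude that $\tau_\ell\leq(1+Ck^{-a})\tau_{\ell'}$, and the roles of $\ell$ and $\ell'$ can be exchanged. These errors are summable over dyadic scales. So $\tau_\ell$ converges to a norm $\tau$ with the same symmetries, and $\tau_\ell/\tau=1+O(\ell^{-a})$. We can then replace $\tau_\ell$ by $\tau$ in Steps~II and~III.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Let $\alpha=a/10$, and let $n$ be so large that Proposition~\ref{hom} and the estimates of Section~\ref{prel} hold. The first three steps do not involve $E$, and we will use them again in Section~\ref{sec3}.

\step{I}{The sharp isoperimetric inequality.}
Let $A\subseteq\C_n$ have volume $R^d$, with $R\geq\ell_n^{10}$. We show that
\begin{equation}\label{isop}
P(A)\geq\lambda|A|^\kappa-CR^{d-1-\alpha}\,.
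\end{equation}
We may assume $P(A)\leq2\lambda|A|^\kappa$. Let $X$ be given by Proposition~\ref{hom}\,(i) with $\ell=\lfloor R^{1/10}\rfloor$ and $\Omega=\R^d$. Then $\PE(X)\leq CR^{d-1}$, so $|X|\leq CR^d$. Using~\eqref{vol} with $b=\lfloor\sqrt R\rfloor$, and recalling that $A=\C\cap\hat A$, we get
\begin{align}\label{goodX}
P_\tau(X)\leq P(A)+CR^{d-1-\alpha}\,, && |X\Delta\hat A|+\big|\theta|X|-|A|\big|\leq CR^{d-1/2}\,.
\end{align}
Now~\eqref{isop} follows from Theorem~\ref{wulff}.

\step{II}{Droplets.}
Let $\rho\geq\ell_n^{10}$ and $x+\rho W\subseteq Q_n$. We apply Proposition~\ref{hom}\,(ii) to $x+(\rho-\sqrt\rho)W$, with $\ell=\lfloor\rho^{1/10}\rfloor$ and $\Omega=\R^d$. Note that $P_\tau(\rho W)=\lambda(\theta|\rho W|)^\kappa$. Using~\eqref{vol} again, we obtain a set $D\subseteq\C\cap(x+\rho W)$ with
\begin{align}\label{drop}
|D|=\theta|\rho W|+O(\rho^{d-1/2})\,, && P(D)\leq\lambda|D|^\kappa+C\rho^{d-1-\alpha}\,.
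\end{align}
Also by~\eqref{vol}, at most $C\rho^{d-1/2}$ points of $\C\cap(x+\rho W)$ are missing from $D$.

\step{III}{A crude correction of the volume.}
Let $Y\subseteq\C$, and let $B\subseteq\Lambda_n$ be a cube containing at least $\max\{j,c|B|\}$ points of $\C\setminus Y$. Then $j$ of these points can be added to $Y$ at the cost of a perimeter $Cj^\kappa$.

Indeed, by the pigeonhole principle some cube $B'\subseteq B$ of side at most $Cj^{1/d}$ contains at least $j$ of them. A suitable initial segment $B''$ of $B'$ in the lexicographic order contains exactly $j$, and $|\partial B''|\leq Cj^\kappa$. So $Y\cup(\C\cap B'')$ is as required. Taking $Y=\emptyset$ and $B=\Lambda_n$, we see in particular that
\begin{equation}\label{crude}
P(E)\leq C|E|^\kappa\qquad\text{for every isoperimetric set }E\,.
\end{equation}

\step{IV}{Choice of a full cube and of an empty one.}
Let now $E$ be as in the statement, $R=|E|^{1/d}$, and $k=|\eps|\leq R^{d(1-\gamma)}$. Put $Y=E$ if $\eps\geq0$, and $Y=\C\setminus E$ otherwise. In both cases $P(Y)=P(E)$, and we have to add $k$ points of $\C_n$ to $Y$. One point costs at most $2d$, so we may assume that $k$ exceeds a large power of $\log n$. We set
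\begin{align*}
\eta:=\min\Big\{\frac\alpha d,\ \frac\gamma{2(d+1)}\Big\}\,, && \rho:=k^{(1+\eta)/d}\,,
\end{align*}
and we observe that
\begin{equation}\label{scales}
\rho\leq\frac{\rho^{d+1}}k=k^{(1+(d+1)\eta)/d}\leq R^{1-\gamma/2}\,.
\end{equation}
Take an integer $s\leq C\rho$ with $\rho W\subseteq Q_s$. Cover $\Lambda_n$ by cubes $B=\Lambda_s(x)\subseteq\Lambda_n$, each point being covered at most $2^d$ times. By~\eqref{relis}, \eqref{fill} and~\eqref{scales},
\[
\sum_B\min\{|B\cap\hat E|,|B\setminus\hat E|\}\leq C\rho K^dR^{d-1}\leq R^d/6\,.
\]
Both $\Lambda_n\cap\hat E$ and $\Lambda_n\setminus\hat E$ have at least $R^d/3$ points. So each of them fills more than half of at least $c(R/\rho)^d$ of the cubes. In each of these two families we take the cube with the smallest term in the above sum. This gives cubes $B_0$ and $B_1$, with centres $x_0$ and $x_1$, such that
\begin{equation}\label{twocubes}
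|(B_0\cap\C)\setminus Y|+|B_1\cap Y|\leq CK^d\rho^{d+1}/R\leq k\,,
\end{equation}
where the last inequality comes from~\eqref{scales}.

\step{V}{Sliding the droplet, and definition of $\beta$.}
Let $m(x)$ be the number of points of $\C\setminus Y$ in $x+\rho W$. By~\eqref{twocubes} and~\eqref{vol}, $m(x_0)\leq k$ and $m(x_1)\geq c\rho^d-k>k$. Along a lattice path from $x_0$ to $x_1$ in $\Lambda_{n-s}$, the function $m$ changes by at most $C\rho^{d-1}$ at each step. So at some point $x$ of the path $k-C\rho^{d-1}\leq m(x)\leq k$. The droplet $D\subseteq x+\rho W$ of Step~II then satisfies
\[
k-C\rho^{d-1/2}\leq|D\setminus Y|\leq k\,.
\]
In particular $|D\cap Y|\geq|D|-k\geq c\rho^d$. The perimeter is submodular, so~\eqref{drop} and~\eqref{isop} give
\[
P(Y\cup D)-P(Y)\leq P(D)-P(D\cap Y)\leq\lambda\big(|D|^\kappa-(|D|-k)^\kappa\big)+C\rho^{d-1-\alpha}\leq C\,\frac k\rho+C\rho^{d-1-\alpha}\,.
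\]
At most $C\rho^{d-1/2}$ points remain to be added. The cube $B_1$ still contains $c\rho^d$ points of $\C\setminus(Y\cup D)$, so by Step~III this costs at most $C\rho^{(d-1/2)\kappa}\leq C\rho^{d-1-\alpha}$.

Finally, $k/\rho=k^{\kappa-\eta/d}$, and $\rho^{d-1-\alpha}\leq k^{\kappa-\eta/d}$ because $\eta d\leq\alpha$. Since $k$ is large, the total cost is at most $k^\beta$ with $\beta:=\kappa-\frac\eta{2d}$.
\end{proof}

\section{Boundedness and shape of isoperimetric sets}\label{sec3}

Throughout this section $n$ is so large that the results of Section~\ref{sec2} apply.

\subsection{Absence of filaments}

With Theorem~\ref{thmA} available, we can follow the truncation argument which proves boundedness in~\cite{CP,PS}.

\begin{proof}[Proof of Theorem~\ref{thmB}]
For integers $t\geq0$, let $S_t$ be the set of the lattice points at distance larger than $t$ from $\Z^d\setminus S$, and let $m(t)=|Y\cap S_t|$. An edge joining $Y\cap S_t$ to $Y\setminus S_t$ has an endpoint in $Y\cap S_t\setminus S_{t+1}$. Hence
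\begin{equation}\label{cut}
P(Y\setminus S_t)\leq P(Y)-P(Y\cap S_t)+4d\big(m(t)-m(t+1)\big)\,.
\end{equation}
Let $E'=E\setminus S_t$ if $Y=E$, and $E'=E\cup(\C\cap S_t)$ otherwise. Then $E'\subseteq\C_n$, $P(E')=P(Y\setminus S_t)$, and the volumes of $E$ and $E'$ differ by $m(t)$.

Suppose that $m(t)\geq(\log n)^{C'}$, with $C'$ large. We claim that
\[
P(E)\leq P(E')+m(t)^\beta+(\log n)^C\,,\qquad\beta=\beta(d,\gamma/2)\,.
\]
This is obvious if $P(E')\geq P(E)$. Otherwise $P(E')\leq C|E'|^\kappa$ by~\eqref{crude}. Since also $|E'|\leq\frac34|\C_n|$ and $m(t)\leq|E'|^{1-\gamma/2}$, Theorem~\ref{thmA} brings $E'$ back to the volume $|E|$, and the claim follows from the minimality of $E$.

We combine the claim with~\eqref{cut}, and we bound $P(Y\cap S_t)$ from below by~\eqref{isop}. As $\beta<\kappa$, we obtain $m(t)-m(t+1)\geq c\,m(t)^\kappa$, and then by concavity
\[
m(t)^{1/d}-m(t+1)^{1/d}\geq c/d\,.
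\]
Therefore $m(t)<(\log n)^{C'}$ for some $t\leq Cm(0)^{1/d}$, which is the assertion.
\end{proof}

\subsection{The shape}

We first turn the estimate of the perimeter into an $L^1$ estimate of the shape by means of Theorem~\ref{wulff}, as is done for periodic lattices in~\cite{CL}. Theorem~\ref{thmB} then makes the estimate uniform.

\begin{proof}[Proof of Theorem~\ref{thmC}]
By its symmetries, $W$ is contained in $Q_{\tau(e_1)}$ and contains the points $\pm\tau(e_1)e_i$. So $|W|\geq(2\tau(e_1))^d/d!$. By~\eqref{volcube}, $|E|\leq\theta(2n+C)^d/d!$, and it follows that $(\rho-C)W\subseteq Q_n$.

For a suitable constant $C_1$, the droplet~\eqref{drop} of radius $\rho-C_1\sqrt\rho$ centred at the origin has volume between $|E|-C\rho^{d-1/2}$ and $|E|$. We complete it by the crude correction of Step~III in the proof of Theorem~\ref{thmA}, with $B=\Lambda_n$. Comparing the result with $E$, and recalling~\eqref{isop}, we get
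\begin{equation}\label{profile}
\big|P(E)-\lambda|E|^\kappa\big|\leq C\rho^{d-1-\alpha}\,.
\end{equation}
Let $X$ be the set associated with $A=E$ in~\eqref{goodX}. Then $P_\tau(X)\leq(1+C\rho^{-\alpha})\,d|W|^{1/d}|X|^\kappa$. By Theorem~\ref{wulff} and~\eqref{goodX}, there is $x\in\R^d$ with
\begin{equation}\label{L1}
|\hat E\Delta(x+\rho W)|\leq C\rho^{d-\alpha/2}=Cr^d\,,\qquad\text{where }r:=\rho^{1-\alpha/(2d)}\,.
\end{equation}
A cap of height $t$ of the convex body $\rho W$ has volume at least $ct^d$, and $\hat E\subseteq Q_{n+3K}$. So~\eqref{L1} also gives $x+\rho W\subseteq Q_{n+Cr}$.

We apply Theorem~\ref{thmB} twice with $\gamma=\alpha/(4d)$: first to $Y=E$ and $S=\Z^d\setminus(x+\rho W)$, and then to $Y=\C\setminus E$ and $S=\Lambda_n\cap(x+\rho W)$. In both cases $|Y\cap S|\leq Cr^d\leq|E|^{1-\gamma}$ by~\eqref{L1}. Hence, up to $(\log n)^C$ points,
\[
\C\cap\big(x+(\rho-Cr)W\big)\subseteq E\subseteq x+(\rho+Cr)W\,,
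\]
which proves~\eqref{incl}.

Let now $E$ be a Cheeger optimiser, and $v=\lfloor|\C_n|/d!\rfloor$. By~\eqref{profile} for an isoperimetric set of volume $v$,
\[
P(E)/|E|\leq(1+Cn^{-\alpha})\,\lambda v^{-1/d}\,.
\]
Since $P(E)\geq1$, we have $|E|\geq cn$, so~\eqref{isop} applies. It yields first $|E|\geq cn^d$, and then $|E|\geq(1-Cn^{-\alpha})v$. Thus~\eqref{incl} holds, with $|\rho W|=(1+O(n^{-\alpha}))(2n)^d/d!$.

It remains to deal with the exceptional points. Take $S=\Z^d\setminus(x+(\rho+Cr)W)$ and $Y=E$, and define $S_t$ and $m(t)$ as in the proof of Theorem~\ref{thmB}, so that $m(0)\leq(\log n)^C$. If $m(t)=m(t+1)>0$, then $P(E\setminus S_t)\leq P(E)-1$ by~\eqref{cut}. Since $m(t)P(E)<|E|$, the set $E\setminus S_t$ would have a smaller ratio than $E$. Hence $m$ decreases strictly until it vanishes, and all of $E$ lies within distance $Cr$ of $x+\rho W$. Conversely, by~\eqref{volcube} every cube of side $\lfloor\sqrt n\rfloor$ in $x+(\rho-Cr)W$ contains more than $(\log n)^C$ points of $\C$, so it meets $E$. The bound on the Hausdorff distance follows.
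\end{proof}

\subsection{The Cheeger constant of the giant component}

Here we use the local form of Proposition~\ref{hom}.

\begin{proof}[Proof of Theorem~\ref{thmD}]
The large components of two good cubes with adjacent centres share a path of diameter $K$. So the open subgraph of $\Lambda_n$ has exactly one component of diameter at least $K$. This component meets every cube $\Lambda_K(y)\subseteq\Lambda_n$, hence it is $\G_n$, and $\C_{n-K}\subseteq\G_n\subseteq\C_n$. In particular, $|\G_n|=\theta(2n)^d+O(Kn^{d-1})$.

We need a rough bound for small sets. Let $H\subseteq\G_n$ with $|H|\leq|\G_n|/2$. Send each point of $\Lambda_n$ to a nearest point of $\G_n$, and let $H'$ be the preimage of $H$. The images of two adjacent points lie in the large component of a good cube contained in $\Lambda_n$. As for~\eqref{fill}, it follows that $H'$ has at most $CK^dP(H;\Lambda_n)$ boundary edges inside $\Lambda_n$. Both $H'$ and $\Lambda_n\setminus H'$ have at least $|H|$ points, so by~\eqref{relis}
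\begin{equation}\label{rough}
P(H;\Lambda_n)\geq cK^{-d}|H|^\kappa\,.
\end{equation}

Let $\ell=\lfloor n^{1/10}\rfloor$. The minimum $h$ is attained by some set $X_0$, by~\eqref{relis} and compactness. We apply Proposition~\ref{hom}\,(ii) to $X=(n+2\ell^3)X_0$ and $\Omega=(-n-1,n+1)^d$, and we intersect the resulting set with $\G_n$. Taking~\eqref{vol} into account, we obtain $H\subseteq\G_n$ with
\begin{align*}
P(H;\Lambda_n)\leq h|X_0|\,n^{d-1}+Cn^{d-1-\alpha}\,, && |H|=\theta|X_0|\,n^d+O(n^{d-1/2})\,.
\end{align*}
The smaller of $H$ and $\G_n\setminus H$ has at least $\theta|X_0|n^d-Cn^{d-1/2}$ points. Therefore $n\Phi_n\leq h/\theta+Cn^{-\alpha}$.

Conversely, let $H$ attain $\Phi_n$. The upper bound just proved and~\eqref{rough} give $|H|\geq cK^{-d^2}n^d$. Also $P(H)\leq Cn^{d-1}$, since only $Cn^{d-1}$ edges leave $\Lambda_n$. Let $X$ be given by Proposition~\ref{hom}\,(i) for $A=H$ and $\Omega=(-n+\ell^3,n-\ell^3)^d$. By~\eqref{fill} and~\eqref{vol}, $\theta|\hat H|=|H|+O(n^{d-1/3})$. So both $\theta|\Omega\cap X|$ and $\theta|\Omega\setminus X|$ are at least $|H|-Cn^{d-1/3}$. By the definition of $h$ and by scaling,
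\[
P(H;\Lambda_n)\geq P_\tau(X;\Omega)-Cn^{d-1-\alpha}\geq\frac{h\,|H|}{\theta n}-Cn^{d-1-\alpha}\,.
\]
Dividing by $|H|/n$, we get $n\Phi_n\geq h/\theta-CK^{d^2}n^{-\alpha}$, which concludes the proof.
\end{proof}

\end{document}
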